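\documentclass[12pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\title[Weak $F$-regularity and reduction modulo $p$]{Weak $F$-regularity and reduction modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\epsilon{\varepsilon}
\def\Spec{\operatorname{Spec}}
\def\Proj{\operatorname{Proj}}
\def\Tr{\operatorname{Tr}}
\def\fpt{\operatorname{fpt}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
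\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{COR}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We construct singularities in characteristic zero that are not of klt type, although all ideals of their local rings are tightly closed. Their reductions modulo $p$ are weakly $F$-regular exactly when a prescribed Calabi--Yau hypersurface has nonzero Hasse invariant. Hence the local Schwede--Smith conjecture fails for weak $F$-regularity, and weak $F$-regularity can hold for infinitely many primes and fail for infinitely many others. We also deduce that tight closure in characteristic zero does not commute with localization.
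\end{abstract}

\maketitle

\section{Introduction}

Hochster and Huneke \cite{HH90} called a ring of positive characteristic \emph{weakly $F$-regular} if all of its ideals are tightly closed. They introduced strong $F$-regularity \cite{HH89} as a variant that behaves well under localization, and they carried tight closure over to characteristic zero by reduction modulo $p$ \cite{HH20}. For $\Q$-Gorenstein singularities the resulting picture is complete. Weak and strong $F$-regularity agree \cite{AM99}, and a singularity in characteristic zero is klt if and only if its reduction is $F$-regular for infinitely many $p$, or equivalently for almost all $p$ (see \cite{HW02}, \cite{Tak04}).

The main open problem is to extend this picture beyond the $\Q$-Gorenstein case. Its global form is due to Schwede and Smith.

\begin{conj}[\textup{\cite[Question 7.1]{SS10}}]\label{conj:SS}
Every projective variety of globally $F$-regular type is of Fano type.
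\end{conj}

This is known for Mori dream spaces \cite{GOST} and for surfaces (\cite{GT}, \cite{HP}, \cite{Oka}). Cascini, Kawakami and Takagi \cite{CKT} proved it for smooth threefolds with nef anti-canonical divisor.

A projective variety is globally $F$-regular if and only if the cone over it is weakly $F$-regular at the vertex (\cite{Smi00}, \cite{LS99}). It is of Fano type if and only if the cone is of klt type, that is, klt for some choice of boundary. Conjecture \ref{conj:SS} is therefore the graded case of the first of the following questions.

\begin{ques}\label{ques}
Let $(X,x)$ be a normal singularity in characteristic zero.
\begin{enumerate}
\item If $\sO_{X_p,x}$ is weakly $F$-regular for almost all $p$, is $X$ of klt type at $x$?
\item If $\sO_{X_p,x}$ is weakly $F$-regular for infinitely many $p$, is it so for almost all $p$?
\item If every ideal of $\sO_{X,x}$ is tightly closed in the characteristic zero sense, is $\sO_{X_p,x}$ weakly $F$-regular for almost all $p$?
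\end{enumerate}
\end{ques}

In this paper, we answer all three questions in the negative. The reason is that, without the $\Q$-Gorenstein hypothesis, weak $F$-regularity of the reductions is an arithmetic condition. For a form $G$ of degree $n+1$ in $y_0,\dots,y_n$ with integer coefficients, we write $\mathrm{Ha}_p(G)\in\F_p$ for the coefficient of $(y_0\cdots y_n)^{p-1}$ in $G^{p-1}$. When $G$ defines a smooth hypersurface, this is its Hasse invariant.

\begin{theo}[Theorem \ref{thm:main}]\label{thmA}
Let $n\ge 0$, and let $G\in\Z[y_0,\dots,y_n]$ be a primitive form of degree $n+1$ such that $(\PP^n_{\Q},\operatorname{div}G)$ is log canonical. Then there is a normal singularity $(X,x)$ of dimension $n+4$ over $\Q$, with a model over $\Z$, that has the following properties.
\begin{enumerate}[label=$(\arabic*)$]
\item Every ideal $I$ of $\sO_{X,x}$ is tightly closed. More precisely, if $u\notin I$, then $u_p\notin (I_p)^*$ for almost all $p$.
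\item $X$ is not of klt type at $x$.
\item For every prime $p$ modulo which $G$ is squarefree,
\[
\sO_{X_p,x}\text{ is weakly $F$-regular}\iff \sO_{X_p,x}\text{ is $F$-pure}\iff \mathrm{Ha}_p(G)\neq 0.
\]
\end{enumerate}
\end{theo}

The choices $G=y_0$ and $G=y_0^3+y_1^3+y_2^3$ give the following.

\begin{COR}\label{corB}
\begin{enumerate}[label=$(\arabic*)$]
\item There is a normal fourfold singularity over $\Q$ that is not of klt type and whose reduction is weakly $F$-regular for every prime $p$.
\item There is a normal sixfold singularity over $\Q$ whose reduction modulo a prime $p\neq 3$ is weakly $F$-regular if and only if $p\equiv 1\pmod 3$.
\end{enumerate}
\end{COR}

Brenner and Katzman \cite{BK06} showed that membership of a given element in the tight closure of a given ideal can depend on $p$. Corollary \ref{corB} (2) shows that the same is true of weak $F$-regularity itself.

Our second theorem concerns the localization problem. Brenner and Monsky \cite{BM10} proved that tight closure does not commute with localization in characteristic two. Their example is specific to that characteristic and does not decide the problem in characteristic zero.

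\begin{theo}[Theorem \ref{thm:loc}]\label{thmC}
Over every field of characteristic zero, there are a normal affine domain $B$ of dimension four, an ideal $I\subset B$ and an element $s\in B$ such that $I^*B_s\neq (IB_s)^*$.
\end{theo}

We do not settle Conjecture \ref{conj:SS} itself. Our singularities are not cones over a single variety, and their general reductions are not strongly $F$-regular. They lie just outside the cases where weak $F$-regularity is known to imply strong $F$-regularity, such as rings of dimension at most three \cite{Wil95}, isolated non-$\Q$-Gorenstein points \cite{Mac96}, and graded rings over a field \cite{LS99}; see also \cite{AP22}.

When $n=0$, our variety $X$ is the relative cone over a family of blow-ups of $\PP^2$ in nine points, with parameter $t$. The special fiber is toric, while the anti-canonical divisor of the generic fiber is nef but not big. Singh's example \cite{Sin99} is an earlier family in which only the special fiber is $F$-regular. What we need in addition is that enough anti-canonical sections of degree $q$ on the special fiber extend modulo $t^{qN}$, for every $N$, once $q$ is large. We write such extensions down as sums over plane partitions.

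These sums are the generating series for the orbifold $\mathbb{C}^3/\Z_3$ studied in \cite{You10}. We were led to them by the theory of $F$-polynomials and its relation to Donaldson--Thomas theory (\cite{DWZ10}, \cite{Nag13}), together with the description of cluster varieties as blow-ups in \cite{GHK15}. The expectation that sections extend to superlinear order came from the work of Ueda and Koike on neighborhoods of cycles of rational curves (see \cite{Koi17}). The proofs below use none of these theories.

\section{Preliminaries}

\subsection{Notation and terminology}
\begin{enumerate}
\item In characteristic $p>0$, the letter $q$ stands for a power $p^e$, and $I^{[q]}$ is the ideal generated by the $q$-th powers of the elements of $I$.
\item For a domain $B$ of characteristic $p$, the \emph{tight closure} $I^*$ of an ideal $I$ consists of those $u\in B$ for which there is $c\neq0$ with $cu^q\in I^{[q]}$ for all large $q$.
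\item An $F$-finite domain $B$ is \emph{$F$-pure} if $B\to F_*B$ splits. It is \emph{strongly $F$-regular} if for every $c\neq 0$ some $B$-linear map $F^e_*B\to B$ sends $c$ to $1$. Both properties pass to localizations. Weakly $F$-regular rings are $F$-pure \cite{FW89}.
\item A normal variety $X$ in characteristic zero is \emph{of klt type at $x$} if $(U,\Delta)$ is klt for some neighborhood $U$ of $x$ and some effective $\Q$-divisor $\Delta$ on $U$.
\item If $R$ and $A$ are rings, we put $R_A=R\otimes_{\Z}A$.
\end{enumerate}

\subsection{Reduction modulo $p$}
Let $B$ be an algebra of finite type over a field $k$ of characteristic zero, with an ideal $I$ and an element $u$. We choose a model of these data over a finitely generated $\Z$-subalgebra $A\subset k$, and indicate the fiber over a closed point $\mu\in\Spec A$ by a subscript. A statement holds for \emph{general} $\mu$ if it holds for all closed points of a dense open subset of $\Spec A$.

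\begin{defn}[\cite{HH20}]
We write $u\in I^*$ if $u_\mu\in (I_\mu)^*$ for general $\mu$.
\end{defn}

Let $\kappa$ be a perfect field of characteristic $p$ and let $\fn=(y_0,\dots,y_n)\subset\kappa[y_0,\dots,y_n]$. The \emph{$F$-pure threshold} of a nonzero polynomial $G\in\fn$ is
\[
\fpt(G)=\sup\{a/q \mid G^a\notin\fn^{[q]}\}.
\]
It is unchanged by extension of $\kappa$. It equals $1$ if $G^{p-1}\notin\fn^{[p]}$, since then $G^{q-1}\notin\fn^{[q]}$ for all $q$. We use two comparison theorems.

\begin{prop}\label{prop:known}
\begin{enumerate}[label=$(\arabic*)$]
\item $($\cite{Tak04}$)$ If $(U,\Delta)$ is an affine klt pair in characteristic zero, then $U_\mu$ is strongly $F$-regular for general $\mu$.
\item $($\cite{HY03}, see also \cite{MTW05}$)$ Let $G\in\Z[y_0,\dots,y_n]$ be a nonzero polynomial vanishing at the origin. As $p\to\infty$, the number $\fpt(G\bmod p)$ converges to the log canonical threshold of $G$ at the origin.
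\end{enumerate}
\end{prop}

\begin{lem}\label{lem:fpt}
Let $0<\lambda<\fpt(G)$ and $0\neq c\in\kappa[y_0,\dots,y_n]$. Then $cG^{\lceil\lambda q\rceil}\notin\fn^{[q]}$ for all large $q$.
\end{lem}

\begin{proof}
Choose $a$ and $q_1$ with $a/q_1\ge\lambda$ and $G^a\notin\fn^{[q_1]}$. For $q=q_1q_2$, flatness of Frobenius gives
\[
(\fn^{[q]}:G^{aq_2})=(\fn^{[q_1]}:G^a)^{[q_2]}\subset\fn^{[q_2]}.
\]
This ideal does not contain $c$ when $q_2$ is large, and $aq_2\ge\lceil\lambda q\rceil$.
\end{proof}

\subsection{The trace map}
On a polynomial ring $\kappa[z_1,\dots,z_r]$, let $\Tr=\Tr_q$ be the additive map given by
\[
\Tr\bigl(\gamma\, (z_1\cdots z_r)^{q-1}z^{qa}\bigr)=\gamma^{1/q}z^a\qquad(\gamma\in\kappa,\ a\in\Z_{\ge0}^r)
\]
and by zero on all other terms. It satisfies $\Tr(f^qg)=f\Tr(g)$, and so it extends to every localization.

\begin{lem}\label{lem:trace}
If $\fa=(\alpha,\beta)$ is an ideal with two generators, then $\Tr(\fa^{qm+q-1})\subset\fa^m$ for all $m\ge0$.
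\end{lem}

\begin{proof}
If $i+j\ge qm+q-1$, then $\lfloor i/q\rfloor+\lfloor j/q\rfloor\ge m$. Hence $\alpha^i\beta^j\in(\fa^m)^{[q]}$.
\end{proof}

\section{A family of blow-ups}\label{sec:family}

In this section, we construct the singularities and study them along the generic fiber of the family.

Fix $G$ as in Theorem \ref{thmA}. Put
\[
\Lambda=\Z[t,(1-t)^{-1}],\qquad P=\Lambda[x_0,x_1,x_2,y_0,\dots,y_n],
\]
and give $P$ the bigrading by the degrees in $x$ and in $y$. Indices of the variables $x_i$ are read modulo $3$. We set
\[
h_i=x_{i+1}^3+t\,x_{i-1}^3,\qquad \ell=x_0+x_1+x_2,
\]
and define four complete intersection ideals
\[
\fa_i=(x_i,h_i)\quad(i=0,1,2),\qquad \fa_3=(\ell,G).
\]
For an integer $d\ge4$, let
\[
R=\bigoplus_{m\ge0}[R]_m,\qquad [R]_m=\bigl(\fa_0^m\cap\fa_1^m\cap\fa_2^m\cap\fa_3^m\bigr)_{(dm,dm)}\subset P.
\]
We write $R_+$ for the part of positive degree and $\fm=(t)+R_+$. Let $\sI$ be the ideal sheaf on $\PP^2_\Lambda\times_\Lambda\PP^n_\Lambda$ defined by $\fa_0\fa_1\fa_2\fa_3$. When $n=0$, the ideal $\fa_3$ imposes no condition on $[R]_m$ or on $\sI$, and the variable $y_0$ can be ignored.

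\begin{lem}\label{lem:ring}
The following hold if $d$ is large.
\begin{enumerate}[label=$(\arabic*)$]
\item $R$ is flat over $\Lambda$. For every $\Lambda$-algebra $\Lambda'$, the module $[R]_m\otimes_\Lambda\Lambda'$ is the set of forms of bidegree $(dm,dm)$ in $P'=P\otimes_\Lambda\Lambda'$ that lie in $\fa_i^mP'$ for all $i$.
\item $R$ is finitely generated over $\Lambda$, and $\Proj R$ is the blow-up along $\sI$. The same description of $\Proj$ holds on each fiber over $\Spec\Lambda$.
\item For every field $k$, the ring $R_k$ is a domain of dimension $n+4$. It is normal if $G$ is squarefree over $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the ideals $\fb_i=(x_i,h_i)$ for $i\le 2$ and $\fb_3=(\ell)$ of $\Lambda[x_0,x_1,x_2]$. They define pairwise disjoint subschemes of $\PP^2_\Lambda$. Indeed, $h_{i+1}=x_{i+2}^3$ on $x_i=x_{i+1}=0$, and $h_i=(t-1)x_{i-1}^3$ on $x_i=\ell=0$. Hence there is an integer $b$ such that $\fb_i+\prod_{j\neq i}\fb_j$ contains $(x_0,x_1,x_2)^b$ for each $i$. It follows that
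\[
(x_0,x_1,x_2)^{2bm}\subset\fa_i^m+\prod_{j\neq i}\fa_j^m.
\]
For $d\ge 2b$ we therefore have an exact sequence
\[
0\to[R]_m\to P_{(dm,dm)}\to\bigoplus_{i=0}^3(P/\fa_i^m)_{(dm,dm)}\to0.
\]
The ring $P/\fa_i$ is flat over $\Lambda$, because $h_i$ is monic in $x_{i+1}$ and $G$ is primitive. As $P/\fa_i^m$ is filtered by free $P/\fa_i$-modules, it is flat as well. So $[R]_m$ is flat, and the sequence stays exact after any base change.

(2) The ideals $\fa_i^m$ are unmixed. Apart from the vacuous case $n=0$, $i=3$, none of their minimal primes contains all the $x_j$ or all the $y_j$. Thus $[R]_m=H^0(\sI^m(dm,dm))$. Take $d$ so large that $\sI(d-1,d-1)$ is globally generated. On the blow-up along $\sI$, the pullback of $\sO(d,d)$ minus the exceptional divisor is then an ample divisor $H$. The ring $R$ agrees with the section ring of $H$ in large degrees, which proves the assertion. By (1), the same argument applies to each fiber.

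(3) By (1), $R_k$ is a subring of $P_k$, and its dimension is given by (2). If $G$ is squarefree, the ideals $\fa_iP_k$ are radical complete intersections. Then $\fa_i^mP_k$ is the set of elements of order at least $m$ at each minimal prime of $\fa_iP_k$. These are valuative conditions, so $R_k$ is normal.
\end{proof}

From now on we fix such a $d$. The singularity of Theorem \ref{thmA} is $X=\Spec R_\Q$ at the point $x$ defined by $\fm$. For a field $k$, we write $\sO_k=(R_k)_{\fm}$.

\begin{lem}\label{lem:rigid}
Let $\kappa$ be a field over which $G$ is squarefree, and let $K=\kappa(t)$. Every form $\theta\in K[x,y]$ of bidegree $(3m,(n+1)m)$ that lies in all $\fa_i^mK[x,y]$ is a $K$-multiple of $(x_0x_1x_2G)^m$.
\end{lem}

\begin{proof}
We first show that a form $f\in K[x]$ of degree $3m$ lying in $(x_i,h_i)^m$ for $i=0,1,2$ is a multiple of $(x_0x_1x_2)^m$. Let $m\ge1$. For degree reasons, $f|_{x_i=0}=c_ih_i^m$ with $c_i\in K$. Computing the coefficient of $x_{i+1}^{3m}$ on the two lines $x_i=0$ and $x_{i+2}=0$ gives $c_i=t^mc_{i+2}$. Hence $c_i=t^{3m}c_i$, so $c_i=0$ for all $i$. Thus $x_0x_1x_2$ divides $f$. It has order one at each prime $(x_i,h_i)$, so the quotient lies in $(x_i,h_i)^{m-1}$, and we conclude by induction.

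Applying this to the coefficients of the monomials in $y$, we get $\theta=(x_0x_1x_2)^m\theta'(y)$. Restriction to $\ell=0$ shows that $G^m$ divides $\theta'$, and these two forms have the same degree.
\end{proof}

\begin{prop}\label{prop:negative}
Let $\kappa$ be a perfect field of characteristic $p$ over which $G$ is squarefree.
\begin{enumerate}[label=$(\arabic*)$]
\item $\sO_\kappa$ is not strongly $F$-regular.
\item If $\sO_\kappa$ is $F$-pure, then $\mathrm{Ha}_p(G)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $K=\kappa(t)$, $B=R\otimes_\Lambda K$ and $Y=\Proj B$. The local ring of $B$ at $B_+$ is a localization of $\sO_\kappa$. Let $c\in B$ be homogeneous of degree $m_0$, and suppose that some linear map $F^e_*B_{B_+}\to B_{B_+}$ sends $c$ to $1$. Clearing denominators and taking a homogeneous component, we obtain a map $F^e_*\sO_Y(m_0H)\to\sO_Y$ that sends $c$ to $1$. Composing it with multiplication by $c$ gives a splitting of $\sO_Y\to F^e_*\sO_Y$.

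The morphism $Y\to\PP^2_K\times\PP^n_K$ is an isomorphism outside a subset of codimension two of the target. So the splitting has the form $\Tr(\theta\,\cdot\,)$, where $\theta\in K[x,y]$ has bidegree $(3(q-1),(n+1)(q-1))$ and is divisible by $c$. Here $\Tr$ is the trace in the variables $t,x,y$.

Over each generic point of the center, $Y$ is the blow-up of the closed point of a two-dimensional regular local ring, and its exceptional divisor has discrepancy one. Since $\theta$ defines a section of $(1-q)K_Y$, it has order at least $q-1$ at these points. By Lemma \ref{lem:rigid}, $\theta$ is a $K$-multiple of $(x_0x_1x_2G)^{q-1}$.

This form is not divisible by $c=\ell x_0^{d-3}x_1x_2y_0^d\in[R]_1$, which proves (1). For (2), take $c=1$ and $q=p$. Since $\Tr(\theta)=1$, the monomial $(x_0x_1x_2y_0\cdots y_n)^{p-1}$ occurs in $\theta$. This means that $\mathrm{Ha}_p(G)\neq0$.
\end{proof}

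\section{Approximate sections from plane partitions}\label{sec:partitions}

In this section, we show that Lemma \ref{lem:rigid} fails badly modulo high powers of $t$.

A \emph{plane partition} is a finite subset $\pi\subset\Z_{\ge0}^3$ that is closed under decreasing coordinates. Elements of $\Z_{\ge0}^3$ are called \emph{boxes}. A box is \emph{free} for $\pi$ if adding it to $\pi$, or removing it from $\pi$, gives another plane partition. We write $\rho(\pi)$ for the number of free boxes.

\begin{lem}\label{lem:free}
For every integer $L\ge1$, we have $\rho(\pi)\le 6|\pi|/L+L^3$.
\end{lem}

\begin{proof}
Each line parallel to the first axis contains at most one addable box and at most one removable box. If such a box has first coordinate at least $L$, then the line contains at least $L$ boxes of $\pi$. So at most $2|\pi|/L$ free boxes have first coordinate at least $L$. The same holds for the other two coordinates, and the remaining boxes lie in $[0,L)^3$.
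\end{proof}

Fix $j\in\Z/3$, and give the box $(u,v,w)$ the \emph{color} $j+u+v+w\in\Z/3$. Let $n_i(\pi)$ be the number of boxes of $\pi$ of color $i$, and let $r_i(\pi)$ be the number of free boxes of color $i$. We put
\[
a_i(\pi)=3n_{i+1}(\pi)-3n_{i-1}(\pi)-\delta_{ij}.
\]

\begin{lem}\label{lem:betti}
We have $a_i(\pi)\ge-r_i(\pi)$ for all $i$.
\end{lem}

\begin{proof}
Let $J\subset\Q[z_1,z_2,z_3]$ be the ideal spanned by the monomials whose exponents are not in $\pi$. Let $\beta_l(T)$ be the generating polynomial of the degrees of the generators of the $l$-th module in its minimal free resolution. Then
\[
(1-T)^3\sum_{(u,v,w)\in\pi}T^{u+v+w}=1-\beta_0(T)+\beta_1(T)-\beta_2(T).
\]
The polynomial $\beta_0$ counts the minimal generators of $J$, which are the addable boxes. The polynomial $\beta_2$ counts the socle of $\Q[z_1,z_2,z_3]/J$ with degrees shifted by $3$, and the socle is spanned by the removable boxes.

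Add up the coefficients of the powers $T^m$ with $m\equiv i-j\pmod 3$. The left side gives $n_i-3n_{i-1}+3n_{i+1}-n_i$. The right side gives at least $\delta_{ij}-r_i$, because $\beta_1$ has nonnegative coefficients.
\end{proof}

We now define
\[
\vartheta_j=\sum_\pi t^{|\pi|}x_0^{a_0(\pi)}x_1^{a_1(\pi)}x_2^{a_2(\pi)}
=\frac1{x_j}\sum_\pi\prod_{i\in\Z/3}\Bigl(\frac{t\,x_{i-1}^3}{x_{i+1}^3}\Bigr)^{n_i(\pi)}.
\]
This is an element of $\Z[x_0^{\pm1},x_1^{\pm1},x_2^{\pm1}][[t]]$. It is homogeneous of degree $-1$ in $x$, and $\vartheta_j\equiv x_j^{-1}\pmod t$.

\begin{lem}\label{lem:theta}
Let $i,j\in\Z/3$ and $L\ge1$. Then $\vartheta_j$ is a $t$-adically convergent sum of terms $t^sx_0^{b_0}x_1^{b_1}x_2^{b_2}h_i^r$ with $s,r\ge0$,
\[
b_i+r\ge0,\qquad\text{and}\qquad b_0,b_1,b_2\ge-\frac{18s}{L}-3L^3.
\]
\end{lem}

\begin{proof}
Call two plane partitions equivalent if they have the same boxes of colors other than $i$. The immediate predecessors of a box of color $i$ have color $i-1$, and its immediate successors have color $i+1$. So within an equivalence class, a box of color $i$ must be present if one of its immediate successors is present, must be absent if one of its immediate predecessors is absent, and can be chosen independently otherwise. The boxes of the last kind are exactly the free boxes of color $i$.

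Thus a class has a smallest member $\pi$, and its members are obtained by adding any subset of $r=r_i(\pi)$ boxes. Its contribution to $\vartheta_j$ is
\[
t^{|\pi|}x^{a(\pi)}\Bigl(1+\frac{t\,x_{i-1}^3}{x_{i+1}^3}\Bigr)^r=t^{|\pi|}x^{a(\pi)}x_{i+1}^{-3r}h_i^r.
\]
By Lemma \ref{lem:betti}, the exponent of $x_i$ in $x^{a(\pi)}x_{i+1}^{-3r}$ is at least $-r$, and all three exponents are at least $-3\rho(\pi)$. Lemma \ref{lem:free} completes the proof.
\end{proof}

\begin{prop}\label{prop:approx}
Let $\Theta$ be a product of $\nu$ series, each equal to $\vartheta_0$, $\vartheta_1$ or $\vartheta_2$. Let $L,M,Q$ be positive integers with
\[
Q\ge\frac{18M}{L}+3L^3\nu.
\]
Then the truncation of $(x_0x_1x_2)^Q\Theta$ modulo $t^M$ is a polynomial in $t,x_0,x_1,x_2$. It lies in the ideal $(x_i,h_i)^Q+(t^M)$ of $\Z[t,x_0,x_1,x_2]$ for $i=0,1,2$.
\end{prop}

\begin{proof}
Fix $i$ and multiply the expansions of Lemma \ref{lem:theta}. This writes $(x_0x_1x_2)^Q\Theta$ as a sum of terms $t^sx^bh_i^r$ with
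\[
b_i+r\ge Q\qquad\text{and}\qquad b_0,b_1,b_2\ge Q-\frac{18s}{L}-3L^3\nu.
\]
Each of the finitely many terms with $s<M$ is therefore a polynomial lying in $(x_i,h_i)^Q$. Their sum has the same truncation as $(x_0x_1x_2)^Q\Theta$.
\end{proof}

\section{The case of ideals containing a power of $t$}\label{sec:key}

In this section, we turn the approximate sections into splittings of Frobenius modulo $t^N$. It is essential that the constant $\epsilon_N$ below does not depend on $p$.

\begin{prop}\label{prop:key}
For $N\ge1$, put $L=72N$ and $\epsilon_N=1/(12L^3)$. Let $\kappa$ be a perfect field of characteristic $p$ such that $\fpt(G\bmod p)>1-\epsilon_N$, and let $0\neq c\in R_\kappa$. Then for all large $q=p^e$, there is an $R_\kappa$-linear map
\[
\psi\colon F^e_*R_\kappa\to R_\kappa/t^NR_\kappa
\]
with $\psi(c)\notin\fm$.
\end{prop}

\begin{proof}
We may multiply $c$ by a power of $1-t$, and so assume that $c\in\kappa[t,x,y]$. Choose a nonzero homogeneous component of $c$, say of degree $m_0$. Write it as $t^jc'$ with $c'|_{t=0}\neq0$. View $c'|_{t=0}$ as a polynomial in $x$ with coefficients in $\kappa[y]$. Among the monomials occurring in it, choose $x^a=x_0^{a_0}x_1^{a_1}x_2^{a_2}$ with $a_0$ maximal, and let $c_0\in\kappa[y]$ be its coefficient. Both $x^a$ and $c_0$ are homogeneous of degree $dm_0$.

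\textbf{Step 1 (The form $\theta$).}
Put $\nu=\lfloor\epsilon_Nq\rfloor$. We take $q>j$ so large that
\[
q-1\ge\frac q2+3L^3dm_0\qquad\text{and}\qquad c_0G^{q-\nu}\notin\fn^{[q]}.
\]
The second condition can be met by Lemma \ref{lem:fpt}. It provides a monomial $y^b$ such that $(y_0\cdots y_n)^{q-1}$ occurs in $y^bc_0G^{q-\nu}$. Let $\Xi$ be the truncation modulo $t^{qN}$ of
\[
(x_0x_1x_2)^{q-1}\,\vartheta_0^{\nu+a_0}\vartheta_1^{a_1}\vartheta_2^{a_2}.
\]
Since $18qN/L=q/4$ and $3L^3\nu\le q/4$, Proposition \ref{prop:approx} applies with $Q=q-1$ and $M=qN$. We put
\[
\theta=t^{q-1-j}\,\Xi\,\ell^{\nu}G^{q-\nu}y^b\in\kappa[t,x,y].
\]
This is a form of bidegree $(3(q-1)-dm_0,\ (n+1)(q-1)-dm_0)$, and
\begin{equation}\label{eq:theta}
\theta\in\fa_i^{q-1}+(t^{qN})\qquad(i=0,1,2,3).
\end{equation}
For $i\le2$ this is Proposition \ref{prop:approx}. For $i=3$ it holds because $\ell^{\nu}G^{q-\nu}\in\fa_3^q$.

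\textbf{Step 2 (The map $\psi$).}
Let $\Tr$ be the trace in the variables $t,x,y$, and let $f\in R_\kappa$ be homogeneous of degree $m$. We set $\psi(f)=0$ if $m\not\equiv m_0\pmod q$. If $m=m_0+qm'$, we set
\[
\psi(f)=\Tr(\theta f)\bmod t^N.
\]
The form $\Tr(\theta f)$ has bidegree $(dm',dm')$, and in particular it is zero if $m'<0$. If $m'\ge0$, then $\theta f\in\fa_i^{qm'+q-1}+(t^{qN})$ by \eqref{eq:theta}. Lemma \ref{lem:trace} gives
\[
\Tr(\theta f)\in\fa_i^{m'}+(t^N)\qquad(i=0,1,2,3).
\]
By Lemma \ref{lem:ring} (1) with $\Lambda'=\kappa[t]/(t^N)$, this means that $\psi(f)$ lies in $R_\kappa/t^NR_\kappa$. The additive extension of $\psi$ satisfies $\psi(g^qf)=g\psi(f)$ for all $f,g\in R_\kappa$.

\textbf{Step 3 (The value $\psi(c)$).}
The degree zero component of $\psi(c)$ is the class of $\Tr(\theta t^jc')\in\kappa[t]$. The $q$-th power of its constant term is the coefficient of $(tx_0x_1x_2y_0\cdots y_n)^{q-1}$ in $\theta t^jc'$. Because $\vartheta_i\equiv x_i^{-1}\pmod t$, this is the coefficient of $x^0(y_0\cdots y_n)^{q-1}$ in
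\[
\Bigl(1+\frac{x_1+x_2}{x_0}\Bigr)^{\nu}\cdot x^{-a}c'|_{t=0}\cdot G^{q-\nu}y^b.
\]
Every term of the first factor other than $1$ has a negative exponent of $x_0$. By the choice of $a_0$, no term of the second factor has a positive exponent of $x_0$. So the coefficient in question is that of $(y_0\cdots y_n)^{q-1}$ in $c_0G^{q-\nu}y^b$, which is nonzero.
\end{proof}

\begin{cor}\label{cor:closed}
Let $\kappa$ be a perfect field of characteristic $p$.
\begin{enumerate}[label=$(\arabic*)$]
\item If $\fpt(G\bmod p)>1-\epsilon_N$, then every ideal of $\sO_\kappa$ containing $t^N$ is tightly closed.
\item If $\mathrm{Ha}_p(G)\neq0$, then $\sO_\kappa$ is weakly $F$-regular.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Suppose that $t^N\in I$ and $cu^q\in I^{[q]}$ for all large $q$, where we may assume $0\neq c\in R_\kappa$. Localizing the map of Proposition \ref{prop:key} at $\fm$ and applying it to $cu^q$, we get $\psi(c)u\in I/(t^N)$. As $\psi(c)$ is a unit, $u\in I$.

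(2) In this case $\fpt(G\bmod p)=1$, so (1) holds for all $N$. By Krull's intersection theorem, every ideal $I\subset\sO_\kappa$ satisfies
\[
I^*\subset\bigcap_{N\ge1}(I+(t^N))^*=\bigcap_{N\ge1}(I+(t^N))=I.\qedhere
\]
\end{proof}

\section{Proof of the Main Theorems}

Throughout this section, $k$ is a field of characteristic zero. We use $R_A$ as a model of $R_k$ over a finitely generated $\Z$-subalgebra $A\subset k$.

\subsection{Proof of Theorem \ref{thmA}}

By Lemma \ref{lem:ring}, $\Spec R_k$ is a normal variety of dimension $n+4$. Theorem \ref{thmA} is the case $k=\Q$ of the following statement.

\begin{thm}\label{thm:main}
\begin{enumerate}[label=$(\arabic*)$]
\item Let $I\subset R_k$ be an ideal and let $u\in R_k$ with $u\notin I\sO_k$. Then $u_\mu\notin(I_\mu\sO_{\kappa(\mu)})^*$ for general $\mu$. In particular, $I^*\sO_k=I\sO_k$.
\item $\Spec R_k$ is not of klt type at $\fm$.
\item If $G$ is squarefree modulo $p$, then $\sO_{\F_p}$ is weakly $F$-regular if and only if it is $F$-pure, if and only if $\mathrm{Ha}_p(G)\neq0$.
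\end{enumerate}
\end{thm}

\begin{proof}
(1) Choose $N$ such that $u\notin I+\fm^N$. By generic freeness, $u_\mu\notin I_\mu+\fm^N$ for general $\mu$. This ideal is $\fm$-primary, so $u_\mu$ is not in its extension to $\sO_{\kappa(\mu)}$.

The log canonical threshold of $G$ at the origin is $1$. Indeed, the blow-up of the origin is crepant for $(\mathbb{A}^{n+1},\operatorname{div}G)$ when the exceptional divisor is given coefficient one, and the resulting pair is log canonical because $(\PP^n,\operatorname{div}G)$ is. By Proposition \ref{prop:known} (2), we have $\fpt(G\bmod p)>1-\epsilon_N$ for almost all $p$. Corollary \ref{cor:closed} (1) now shows that $(I_\mu+\fm^N)\sO_{\kappa(\mu)}$ is tightly closed for general $\mu$. It therefore contains $(I_\mu\sO_{\kappa(\mu)})^*$.

(2) Otherwise $\sO_{\kappa(\mu)}$ would be strongly $F$-regular for general $\mu$ by Proposition \ref{prop:known} (1). Since $G$ is squarefree modulo almost all primes, this contradicts Proposition \ref{prop:negative} (1).

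(3) Weakly $F$-regular rings are $F$-pure. The other two implications are Proposition \ref{prop:negative} (2) and Corollary \ref{cor:closed} (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
For $G=y_0$ we have $\mathrm{Ha}_p(G)=1$ for every $p$. The Fermat cubic is squarefree modulo every $p\neq3$. Its Hasse invariant is $(p-1)!/(\frac{p-1}{3}!)^3\neq0$ if $p\equiv1\pmod3$, and it is zero otherwise.
\end{proof}

\subsection{Proof of Theorem \ref{thmC}}

In this subsection $n=0$ and $G=y_0$. We need an element of a tight closure that works for almost all primes at once, and we find it with the following standard lemma.

\begin{lem}\label{lem:koszul}
Let $D$ and $M$ be Cartier divisors on a scheme, and let $f_1,f_2,f_3\in H^0(D)$ have no common zero. Consider the map $(f_1,f_2,f_3)\colon H^0(M-D)^{\oplus3}\to H^0(M)$.
\begin{enumerate}[label=$(\arabic*)$]
\item If $H^1(M-2D)=H^2(M-3D)=0$, then the map is surjective.
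\item If $H^1(M-D)=H^2(M-2D)=0$, then its cokernel surjects onto $H^2(M-3D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Split the Koszul complex of $f_1,f_2,f_3$, twisted by $M$, into two short exact sequences and take cohomology.
\end{proof}

\begin{thm}\label{thm:loc}
There are an ideal $I\subset R$, an element $u\in R$ and a nonzero polynomial $s\in\Z[t]$ such that
\[
u\in\bigl(IR_k[1/s]\bigr)^*\qquad\text{and}\qquad u\notin(IR_k)^*R_k[1/s].
\]
\end{thm}

\begin{proof}
Let $s$ be a nonzero multiple of $3t(1-t)$, which we will enlarge below, and let $\mathcal S=\Proj R[1/s]$. A geometric fiber $S$ of $\mathcal S\to\Spec\Z[t,1/s]$ is the blow-up of $\PP^2$ in nine distinct points, three on each coordinate line and none at a vertex. The strict transform $C$ of the coordinate triangle is anti-canonical. It has degree zero on each of its components, so it is nef on $S$. The ring $R[1/s]$ is the section ring of $H$ on $\mathcal S$, and the same is true modulo $p$. We regard $H^0(mH-lC)$, for $l\ge0$, as a submodule of $H^0(mH)$.

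\textbf{Step 1 (The choice of $I$ and $u$).}
Take $b>0$ such that $bH$ and $bH-C$ are very ample on the generic fiber $S_{\Q(t)}$. On this surface choose two triples
\[
f_1,f_2,f_3\in H^0(2bH),\qquad g_1,g_2,g_3\in H^0(bH-C),
\]
each without common zeros. By Kodaira vanishing, Lemma \ref{lem:koszul} (2) applies with $D=2bH$ and $M=6bH-C$. Since $H^2(-C)=H^2(K_{S_{\Q(t)}})\neq0$, there is a section
\[
u\in H^0(6bH-C),\qquad u\notin\sum_if_i\,H^0(4bH-C).
\]
After clearing denominators, the $f_i$, the $g_j$ and $u$ belong to $R$. After enlarging $s$, they are sections of the same divisors on $\mathcal S$, both triples have no common zero on $\mathcal S$, and $bH-C$ is ample on all fibers. Let $I\subset R$ be generated by the nine products $f_ig_j$. By construction,
\begin{equation}\label{eq:notin}
u\notin I\cdot\bigl(R\otimes_\Lambda k(t)\bigr).
\end{equation}

\textbf{Step 2 (Membership after inverting $s$).}
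Let $p$ be a prime with $s\not\equiv 0\pmod p$, and work on $\mathcal S_{\F_p}$. Each geometric fiber $S$ is Frobenius split, since the splitting $(x_0x_1x_2)^{p-1}$ of $\PP^2$ has multiplicity $p-1$ at the nine points. So ample divisors on $S$ have no higher cohomology \cite{MR85}. Moreover $H^2(S,H-qC)$ is dual to $H^0(S,(q-1)C-H)$, which is zero because $C$ is nef and $((q-1)C-H)\cdot C<0$. As the base is affine, these vanishings also hold on $\mathcal S_{\F_p}$.

Fix a nonzero $c\in R_{\F_p}$ of degree one. We apply Lemma \ref{lem:koszul} (1) to the sections $f_i^q$, with $D=2bqH$ and $M=(6bq+1)H-qC$. Here $M-2D$ is ample and $M-3D=H-qC$. Hence
\[
cu^q=\sum_if_i^qw_i\qquad\text{with}\qquad w_i\in H^0((4bq+1)H-qC).
\]
We apply the lemma again to the sections $g_j^q$, with $D=q(bH-C)$ and $M=(4bq+1)H-qC$. This time
\[
M-2D=(2bq+1)H+qC\qquad\text{and}\qquad M-3D=(bq+1)H+2qC
\]
are ample, and $M-D=(3bq+1)H$. So each $w_i$ lies in $(g_1^q,g_2^q,g_3^q)R_{\F_p}[1/s]$. Thus $cu^q\in I^{[q]}R_{\F_p}[1/s]$ for all $q$. These relations persist over every finite extension of $\F_p$, and therefore $u\in(IR_k[1/s])^*$.

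\textbf{Step 3 (Non-membership before inverting $s$).}
Suppose that $s^lu\in(IR_k)^*$ for some $l\ge0$. By Theorem \ref{thm:main} (1), there is $w\in R_k\setminus\fm$ with $ws^lu\in IR_k$. The degree zero component $w_0$ of $w$ is nonzero. Since $I$ and $u$ are homogeneous, $w_0s^lu\in IR_k$. This contradicts \eqref{eq:notin}, because $w_0s^l$ is a unit of $k(t)$.
\end{proof}

\begin{rem}
One can weaken Question \ref{ques} (3) by asking only for infinitely many primes with weakly $F$-regular reduction. By Theorem \ref{thmA}, a positive answer would imply that every smooth Calabi--Yau hypersurface over $\Q$ has nonzero Hasse invariant at infinitely many primes. This is a special case of the weak ordinarity conjecture of Musta\c{t}\u{a} and Srinivas \cite{MS11}.
\end{rem}

\end{document}
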